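\documentclass[fleqn,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}{\bf Lemma}[section]
\newtheorem{coro}{\bf Corollary}[section]

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\rk}{{\rm rk}\,}
\newcommand{\Id}{{\rm Id}}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Proximity gaps and optimal list decoding on roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns Reed--Solomon codes evaluated at the $n$th roots of unity. The proximity gap problem asks how many words on a line can be close to such a code without a common reason. At a fixed distance from capacity the known bounds are polynomial in $n$. Over fields of characteristic zero, or of sufficiently large characteristic, we obtain the optimal bound $O(n)$, and the bound $O(1)$ if an arbitrarily small loss in distance is allowed. When $n$ has no small prime factor we also show that these codes asymptotically attain the generalized Singleton bound for every list size. Both results follow from an interpolation theorem, which we prove by averaging over Galois conjugates and applying ergodic theory.

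\bigskip
\noindent {\bf 2020 MS Classification:} Primary 94B65; Secondary 11R18, 37A44.
\end{abstract}

\section{Introduction}

Let $K$ be a field containing a primitive $n$th root of unity $\zeta$, where $n\ge2$, and let $\mu_n$ be the group generated by $\zeta$. For $1\le k\le n$, the {\em Reed--Solomon code} of dimension $k$ on $\mu_n$ consists of the restrictions to $\mu_n$ of the polynomials of degree less than $k$. By a {\em word} we mean any function $w:\mu_n\to K$. We say that $w$ {\em has degree less than $k$ on} a set $S\subset\mu_n$ if it coincides on $S$ with such a polynomial. This condition is empty for $|S|\le k$. We are interested in sets with
\begin{equation}\label{capacity}
|S|\ge k+\varepsilon n\,,
\end{equation}
where $\varepsilon\in(0,1)$ is fixed but arbitrarily small. Results in this range are said to hold {\em up to capacity}.

Given words $w_0,\ldots,w_\ell$ and $\gamma\in K$, put
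\[
w^{(\gamma)}=w_0+\gamma w_1+\cdots+\gamma^\ell w_\ell\,.
\]
For an integer $t\ge1$, we call $\gamma$ {\em $t$-exceptional} if there is a set $S$ satisfying (\ref{capacity}) such that $w^{(\gamma)}$ has degree less than $k$ on $S$, but there is no $S'\subset S$ with $|S\setminus S'|<t$ on which all of $w_0,\ldots,w_\ell$ have degree less than $k$. Let $N_t$ denote the number of $t$-exceptional elements of $K$.

The problem of bounding $N_t$ arises in the analysis of succinct proof systems, where $n$ is usually a power of $2$. The case $t=1$ is known as {\em mutual correlated agreement}, and is among the open problems surveyed by Arnon, Boneh and Fenzi \cite{ABF}. For a slightly weaker notion, and for $|S|$ above the Johnson threshold $\sqrt{kn}$, Ben-Sasson, Carmon, Ishai, Kopparty and Saraf \cite{BCIKS} bounded the number of exceptions by $O(n^2)$. They conjectured that polynomial bounds persist up to capacity. Their bound was improved to $O(n)$ by Ben-Sasson, Carmon, Hab\"ock, Kopparty and Saraf \cite{BCHKS}, who also obtained $O(1)$, with a small loss in distance, in the range of unique decoding.

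The original conjecture allowed $\varepsilon$ to decrease with $n$, and in that form it was disproved by Crites and Stewart \cite{CS}. Krachun, Kazanin and Hab\"ock \cite{KKH} constructed lines with $2^{\Omega(1/\varepsilon)}$ exceptions on multiplicative subgroups. For fixed $\varepsilon$, Goyal and Guruswami \cite{GG} reached capacity for folded codes and for random evaluation points. Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} then showed that Reed--Solomon codes over prime fields have lists of polynomial size up to capacity, on any evaluation set. Jeronimo \cite{Jer} obtained a corresponding bound for the number of exceptions; see also Harsha, Kumar and Saptharishi \cite{HKS}. These bounds are powers of $n$ with an exponent depending on $\varepsilon$.

A related problem is to find the exact radius up to which a code has lists of a given size $L$. Shangguan and Tamo \cite{ST} showed that the relative radius is asymptotically at most $\frac{L}{L+1}(1-\frac kn)$. This is the {\em generalized Singleton bound}. Brakensiek, Gopi and Makam \cite{BGM} proved that generic evaluation points attain it, and Alrabiah, Guruswami and Li \cite{AGL} that random points in a field of linear size approach it. Evaluation sets designed for list decoding have been constructed by Chatterjee et al.\ \cite{CGGGRZ}. These results do not determine the radius for a prescribed set such as $\mu_n$.

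Here we treat both problems on $\mu_n$, in characteristic zero and in large characteristic. Briefly, a counterexample gives a linear system with too many solutions. The automorphisms $\zeta\mapsto\zeta^d$ preserve the number of solutions while rearranging the conditions around the unit circle. For a random $d$ the solutions converge to a stationary holomorphic curve, and the structure theory of Host and Kra \cite{HK} shows that this curve cannot exist.

\subsection{The main results}

Our first theorem holds for every $n$.

\begin{theorem}\label{gaps}
For $\varepsilon\in(0,1)$ and $\ell\ge1$ there is a constant $c_1=c_1(\varepsilon,\ell)$ with the following property. If the characteristic of $K$ is zero or exceeds $\exp(n^{c_1})$, then for all $k$, $t$ and $w_0,\ldots,w_\ell$ we have
\begin{equation}\label{gap_bound}
N_t\le c_1\,\frac nt\,.
\end{equation}
\end{theorem}

Thus $N_1=O(n)$, and $N_t$ is bounded independently of $n$ when $t$ is proportional to $n$. The order $n/t$ is best possible (Section \ref{Examples}).

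For the second problem, let ${\rm agr}(f,w)$ denote the number of points of $\mu_n$ at which $f$ and $w$ agree.

\begin{theorem}\label{lists}
For $\varepsilon\in(0,1)$ and $L\ge1$ there is a constant $c_2=c_2(\varepsilon,L)$ with the following property. Suppose that all prime factors of $n$ exceed $c_2$, and that the characteristic of $K$ is zero or exceeds $\exp(n^{c_2})$. Then for any word $w$ and any distinct polynomials $f_0,\ldots,f_L$ of degree less than $k$ we have
\[
\sum_{i=0}^L{\rm agr}(f_i,w)\le n+Lk+\varepsilon n\,.
\]
In particular, a ball of relative radius $\frac{L}{L+1}(1-\frac kn)-\varepsilon$ contains at most $L$ codewords.
\end{theorem}

This applies to every large prime $n$. The conclusion fails when $n$ has a small divisor $a\ge3$ (Section \ref{Examples}).

The results have two limitations. The constants come from a compactness argument and are not explicit. Also, the characteristic required is far larger than that of the fields used in practice, for which we prove nothing.

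\subsection{An interpolation theorem}

By a {\em pattern} in $\C^r$ we mean a map $U$ from $\Z/n$ to the set of subspaces of $\C^r$. A {\em solution} of $U$ is a vector $f\in\C[X]^r$ with
\[
f(\zeta^x)\in U(x)\quad\mbox{for all } x\in\Z/n\,.
\]
Given a Hermitian metric on $\C^r$, let $\Pi_W$ be the orthogonal projection onto the subspace $W$. For $Q\ge1$ put
\[
\lambda_Q(U)=\sum_b\Big\|\frac1n\sum_{x\in b}\Pi_{U(x)}\Big\|\,,
\]
where $b$ runs over the residue classes modulo $\gcd(Q,n)$ and $\|\cdot\|$ is the operator norm. For a field automorphism $\sigma$ of $\C$, let $\sigma U$ be the pattern $x\mapsto\sigma(U(x))$.

\begin{theorem}\label{interpolation}
For $r_0,m\ge1$ and $\eta\in(0,1)$ there is an integer $Q=Q(r_0,m,\eta)$ with the following property. Let $n\ge Q$, $r\le r_0$ and $\lambda\ge0$, and let $U$ be a pattern in $\C^r$ taking at most $m$ values. Suppose that for every automorphism $\sigma$ of $\C$ there is a metric in which $\lambda_Q(\sigma U)\le\lambda$. Then every nonzero solution $f$ of $U$ satisfies
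\[
\deg f\ge(1-\lambda-\eta)n\,.
\]
\end{theorem}

When $n$ has no small prime factor this gives an asymptotic formula. Let $h_k(U)$ be the dimension of the space of solutions of degree less than $k$. Counting the conditions on polynomials with values in a subspace $W$, we see that $h_k(U)$ is at least
\[
F(W)=k\dim W-\sum_x\dim\big(W/(W\cap U(x))\big)\,.
\]
The same lower bound holds for any $n$ evaluation points.

\begin{coro}\label{dimension}
Let $U$ be a pattern in $\C^r$ taking at most $m$ values. If all prime factors of $n$ exceed $Q(r,m,\eta)$, then for $1\le k\le n$
\[
0\le h_k(U)-\max_WF(W)\le4r\eta n\,.
\]
\end{coro}

\section{Lemmas used in the proofs}

We collect here the auxiliary results. We write $e(\theta)=\exp(2\pi i\theta)$, and $\E$ stands for an expectation or for an average over a finite set.

\subsection{Metrics adapted to subspaces}

The first lemma is an instance of the theory of Kempf and Ness \cite{KN}. For lines in general position, part (i) is the normal form of Forster \cite{Forster}.

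\begin{lemma}\label{metric}
Let $U_1,\ldots,U_m$ be subspaces of $V=\C^r$ and let $p_1,\ldots,p_m\ge0$. For a subspace $W\ne0$ put $\rho(W)=\sum_ip_i\dim(W\cap U_i)/\dim W$.
\begin{itemize}
\item[{\rm(i)}] If $\rho(W)<\rho(V)$ for all $W\ne0,V$, then $\sum_ip_i\Pi_{U_i}=\rho(V)\Id$ in some metric.
\item[{\rm(ii)}] If $\rho(W)\le\lambda$ for all $W\neq0$, and $\eta>0$, then $\|\sum_ip_i\Pi_{U_i}\|<\lambda+\eta$ in some metric.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\xi_i$ be a Pl\"ucker vector of $U_i$, and put $\Phi(g)=\sum_ip_i\log|g\xi_i|$ for $g\in{\rm SL}(V)$. Let $A\ne0$ be Hermitian of trace zero, with eigenvalues $a_1\le\cdots\le a_r$, and let $W_j$ be spanned by its first $j$ eigenvectors. The function $s\mapsto\Phi(\exp sA)$ is convex, and its slope at $+\infty$ is
\[
a_rr\rho(V)-\sum_{j<r}(a_{j+1}-a_j)\,j\rho(W_j)>\rho(V)\sum_ja_j=0\,.
\]
Since $\Phi$ is invariant under unitary matrices on the left and the sphere $\|A\|=1$ is compact, $\Phi$ attains its minimum at some $g$. Differentiating there, we find that $\sum_ip_i\Pi_{gU_i}$ is scalar. Its trace is $r\rho(V)$, and we pull back the metric by $g$.

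(ii) We use induction on $r$. If (i) does not apply, the maximum of $\rho$ is attained at some $W\ne V$. Then the subspaces $U_i\cap W$ of $W$, and the images $\overline U_i$ in $V/W$, satisfy the hypothesis with $\rho(W)$ in place of $\lambda$. Choose metrics for them and identify $V$ with the orthogonal sum $W\oplus V/W$. Let $g_s$ act as $s$ on $W$ and as $1$ on $V/W$. As $s\to0$, the subspace $g_sU_i$ tends to $(U_i\cap W)\oplus\overline U_i$. So we may pull back the metric by $g_s$ with $s$ small.
\end{proof}

Let $m>\ell+1$ and let $\gamma_1,\ldots,\gamma_m\in K$ be distinct. Denote by $P\subset K^m$ the space of vectors $(g(\gamma_i))_i$ with $\deg g\le\ell$. The vectors whose last $\ell+1$ coordinates vanish form a complement $V$ of $P$. For $A\subset\{1,\ldots,m\}$ put
\begin{equation}\label{UA}
U_A=\{v\in V: v\mbox{ agrees on $A$ with an element of }P\}\,.
\end{equation}
Let $A_\theta$ be the random subset that contains each index independently with probability $\theta$.

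\begin{lemma}\label{random_subset}
Let $K=\C$, $\eta\in(0,1)$ and $m\ge6(\ell+1)^2/\eta^2$. Then $V$ has a metric in which $\|\E\,\Pi_{U_{A_\theta}}\|\le1-\theta+\eta$ for all $\theta\in[0,1]$.
\end{lemma}

\begin{proof}
Put $D=\ell+1$. Any $D$ of the vectors $(1,\gamma_i,\ldots,\gamma_i^\ell)$ are independent, so Lemma \ref{metric} (i) applies to the lines that they span. After rescaling the coordinates of $\C^m$, we may therefore write
\[
P=\{(u_i^*y)_i:y\in\C^D\}\,,\qquad|u_i|=1\,,\qquad\sum_iu_iu_i^*=\frac mD\,\Id\,.
\]
Identify $V\cong\C^m/P$ with $P^\bot$. The orthogonal complement of $U_A$ in $P^\bot$ then consists of the vectors of $P^\bot$ supported on $A$.

Let $v\in P^\bot$ be a unit vector, so that $\sum_iv_iu_i=0$. We have
\[
1-|\Pi_{U_A}v|^2=\sum_{i\in A}|v_i|^2-z_A\,,
\]
where $z_A\le1$ is the squared length of the projection of $v|_A$ onto $P|_A$. Put $y_A=\sum_{i\in A}v_iu_i$ and $G_A=\sum_{i\in A}u_iu_i^*$. If $G_A$ is invertible, then $z_A=y_A^*G_A^{-1}y_A$.

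We may assume that $\theta\ge\eta$. For $A=A_\theta$ we have $\E|y_A|^2\le\theta$. The matrix $G_A$ has mean $(\theta m/D)\Id$ and variance at most $\theta m$ in the Hilbert--Schmidt norm. By Chebyshev's inequality, $G_A\ge\frac{\theta m}{2D}\Id$ outside an event of probability at most $4D^2/(\theta m)$. Hence
\[
\E z_A\le\frac{2D}m+\frac{4D^2}{\theta m}\le\eta\,,
\]
and $\E|\Pi_{U_A}v|^2\le1-\theta+\eta$.
\end{proof}

\subsection{Selecting nearly independent events}

The next lemma is a form of the subsequence principle associated with de Finetti's theorem.

\begin{lemma}\label{selection}
For $m,Q\ge1$ and $\eta>0$ there is an integer $a$ with the following property. Let $R$ be a random variable with values in $\{1,\ldots,Q\}$, and let $C_1,\ldots,C_a$ take values in $\{0,1\}$. Then there are indices $i_1<\cdots<i_m$ such that the law of $(R,\{j:C_{i_j}=1\})$ is within $\eta$, in the $\ell^1$-norm, of the law of a pair $(R',A)$ of the following kind: $(R',\theta)$ is a random element of $\{1,\ldots,Q\}\times[0,1]$, and given $(R',\theta)$ the set $A$ is distributed as $A_\theta$.
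\end{lemma}

\begin{proof}
Suppose that there is a counterexample for every $a$. Along a subsequence their finite-dimensional distributions converge to those of an infinite sequence $R,C_1,C_2,\ldots$ A subsequence of the $C_i$ converges weakly in $L^2$ to a function $\theta$ with values in $[0,1]$. Let first $i_m$, then $i_{m-1}$, and so on, tend to infinity in this subsequence. Then
\[
\Prob\big(R=b,\ \{j:C_{i_j}=1\}=A\big)\to\E\big(1_{R=b}\,\theta^{|A|}(1-\theta)^{m-|A|}\big)\,.
\]
So some choice of indices has the required property with $\eta/2$. The same indices work, with $\eta$, in all sufficiently late counterexamples, which is a contradiction.
\end{proof}

\subsection{Passing to positive characteristic}

\begin{lemma}\label{transfer}
Fix $B$ and $m$. Let $M$ be a matrix with at most $Bn$ rows and columns. Suppose that its entries lie in $\Z[\gamma_1,\ldots,\gamma_m,Z]$, have degree at most $Bn$, and have coefficients of total absolute value at most $B$. Suppose also that the columns of $M$ are independent whenever the $\gamma_i$ are distinct complex numbers and $Z$ is a primitive $n$th root of unity. Then the same is true over every field of characteristic greater than $\exp(n^c)$, where $c=c(B,m)$.
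\end{lemma}

\begin{proof}
By Theorem 1 of Krick, Pardo and Sombra \cite{KPS}, if $s$ integer polynomials in $N$ variables, of degree at most $d$ and logarithmic height at most $h$, have no common complex zero, then the ideal that they generate over $\Z$ contains a positive integer whose logarithm is $O_N(d^N(h+\log s+d))$. We apply this to the maximal minors of $M$, the $n$th cyclotomic polynomial in $Z$, and $1-Y\prod_{i<j}(\gamma_i-\gamma_j)$. Here $N=m+2$, and $d$, $h$, $\log s$ are $O(n^2)$. The polynomials have no common zero in any characteristic that does not divide the resulting integer.
\end{proof}

\subsection{Stationary holomorphic curves}\label{Curves}

A {\em system} $X$ is a standard Borel probability space with an invertible measure preserving map $T$. In this subsection all systems are ergodic. A {\em stationary measure} is a measurable family $(\nu_x)_{x\in X}$ of locally finite positive measures on $\C$ with $\nu_{Tx}(S)=\nu_x(S+1)$. Its {\em density} is
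\[
\overline\nu=\E\,\nu_x(\{0\le{\rm Re}\,z<1\})\in[0,\infty]\,.
\]

\begin{lemma}\label{Jensen}
Let $\nu,\nu'$ be stationary measures with $\overline{\nu'}<\infty$. Suppose that for almost every $x$ there is a difference of subharmonic functions $\psi$ with $\frac1{2\pi}\Delta\psi=\nu_x-\nu'_x$, whose mean over the circle $|z|=R$ is at most $2cR+o(R)$. Then $\overline\nu\le\overline{\nu'}+c$.
\end{lemma}

\begin{proof}
The disc $D_R=\{|z|\le R\}$ lies in the strip $|{\rm Re}\,z|\le R$. For every fixed $y<R$ it contains the rectangle $|{\rm Re}\,z|\le R-y$, $|{\rm Im}\,z|\le y$. So the ergodic theorem gives $\nu_x(D_R)/(2R)\to\overline\nu$ almost surely, and likewise for $\nu'$. By Jensen's formula, the mean of $\psi$ equals $\int_1^R(\nu_x-\nu'_x)(D_s)\,ds/s+O(1)$. It remains to divide by $2R$.
\end{proof}

Give $\C^r$ its standard metric. A {\em curve} $W$ of rank $s$ over $X$ is a measurable family of holomorphic maps $W_x$, from $\C$ to the Grassmannian of $s$-dimensional subspaces of $\C^r$, with $W_{Tx}(z)=W_x(z+1)$. It defines the stationary measure $\nu_W=\frac1{2\pi}\Delta\log|\xi|$, where $\xi$ is a local holomorphic Pl\"ucker vector without zeros. We put $\deg W=\overline{\nu_W}$, and we require this number to be finite.

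Fix subspaces $U_1,\ldots,U_m$ of $\C^r$ and a number $\lambda\ge0$. A {\em weight} on $X$ is a measurable map $p=(p_1,\ldots,p_m)$ into the simplex of probability vectors. For a curve $W$ over an ergodic extension of $X$, put
\[
\chi_p(W)=\E\sum_ip_i\dim\big(W(0)\cap U_i\big)-\deg W-\lambda\,\rk W\,.
\]
Clearly $\chi_p(W)\le r$, and
\begin{equation}\label{Lipschitz}
|\chi_p(W)-\chi_{p'}(W)|\le r\,\E\sum_i|p_i-p'_i|\,.
\end{equation}
We call $(X,p)$ {\em unstable} if $\chi_p(W)>0$ for some such curve.

Let $W,W'$ be curves over the same system. The subspaces $W_x(z)\cap W'_x(z)$ and $W_x(z)+W'_x(z)$ have constant dimension outside a discrete set of $z$, and extend holomorphically across that set. We denote the resulting families by $W^-$ and $W^+$. By ergodicity their ranks are almost surely constant.

\begin{lemma}\label{supermodular}
The families $W^\pm$ are curves, and
\[
\chi_p(W^-)+\chi_p(W^+)\ge\chi_p(W)+\chi_p(W')\,.
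\]
\end{lemma}

\begin{proof}
Consider the map of holomorphic vector bundles
\[
\phi:W/W^-\oplus W'/W^-\to W^+/W^-\,.
\]
It is generically an isomorphism. Let $\nu_0$ be the divisor of its determinant. By Hadamard's inequality, the function $\psi=\log|\det\phi|$, computed in the induced metrics, is nonpositive. Moreover
\[
\frac1{2\pi}\Delta\psi=\nu_0+\nu_{W^-}+\nu_{W^+}-\nu_W-\nu_{W'}\,.
\]
Lemma \ref{Jensen} gives
\begin{equation}\label{degrees}
\overline{\nu_0}+\deg W^-+\deg W^+\le\deg W+\deg W'\,.
\end{equation}
The codimension of $W^-(0)$ in $W(0)\cap W'(0)$ is $\dim\ker\phi(0)$, which is at most $\nu_0(\{0\})$. Hence, for any subspace $U$,
\begin{multline*}
\dim(W(0)\cap U)+\dim(W'(0)\cap U)\\
\le\dim(W^-(0)\cap U)+\dim(W^+(0)\cap U)+\nu_0(\{0\})\,.
\end{multline*}
Since $\E\,\nu_0(\{0\})\le\overline{\nu_0}$ and $\rk W^-+\rk W^+=\rk W+\rk W'$, the lemma follows from (\ref{degrees}).
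\end{proof}

The next argument is modelled on the uniqueness of the Harder--Narasimhan filtration \cite{HN}.

\begin{lemma}\label{descent}
Let a connected Lie group $H$ act on $X$ by measure preserving maps that commute with $T$, the action on $L^1(X)$ being continuous. Let $X/H$ be the factor of $H$-invariant functions. If $(X,p)$ is unstable, then so is $(X/H,\E(p\,|\,X/H))$.
\end{lemma}

\begin{proof}
Suppose that $\chi_p$ takes the value $2c>0$. Put $\delta=c/(r^2+1)$ and $\chi^*(W)=\chi_p(W)+\delta(\rk W)^2$. Let $M$ be the supremum of $\chi^*$ over all curves over ergodic extensions of $X$. Choose an extension $Y$ and a curve $W$ over $Y$ with $\chi^*(W)>M-\delta/2$. Then $\chi_p(W)>0$.

We claim that a curve $W'$ over an ergodic extension of $Y$ must equal $W$ if
\begin{equation}\label{competitor}
\rk W'=\rk W\quad\mbox{and}\quad\chi_p(W')\ge\chi_p(W)-\delta\,.
\end{equation}
Otherwise $\rk W^\pm=\rk W\pm j$ with $j\ge1$, and Lemma \ref{supermodular} gives
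\[
\chi^*(W^-)+\chi^*(W^+)\ge\chi^*(W)+\chi^*(W')+2\delta>2M\,,
\]
which is impossible.

Consider the relatively independent product $Y\times_XY$. Almost every ergodic component projects onto $Y$ in both coordinates, so on such a component the two copies of $W$ satisfy (\ref{competitor}). They therefore coincide almost everywhere on $Y\times_XY$. This means that $W$ is a curve over $X$.

For $g\in H$ we have $\chi_p(W\circ g)=\chi_{p\circ g^{-1}}(W)$. By (\ref{Lipschitz}), the curve $W\circ g$ satisfies (\ref{competitor}) for all $g$ near the identity. These elements generate $H$, so $W$ is a curve over $X/H$. Finally, $\chi_p(W)$ does not change when $p$ is replaced by $\E(p\,|\,X/H)$.
\end{proof}

A {\em nilsystem} is a translation on a compact quotient $G/\Gamma$ of a nilpotent Lie group by a discrete subgroup. We say that an ergodic system is {\em of nil type} if each weight on it is an $L^1$-limit of its conditional expectations on factors that are nilsystems. Let $\mathcal B$ be the Bernoulli shift on $[0,1]^\Z$, and let $\mathcal I_M$ denote the $\sigma$-algebra of $T^M$-invariant sets.

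\begin{coro}\label{stable}
Let $Z$ be of nil type and let $p$ be a weight on $Z\times\mathcal B$. If
\begin{equation}\label{periodic}
\E\,\Big\|\sum_i\E(p_i\,|\,\mathcal I_M)\,\Pi_{U_i}\Big\|\le\lambda\quad\mbox{for all }M\ge1\,,
\end{equation}
then $(Z\times\mathcal B,p)$ is not unstable.
\end{coro}

\begin{proof}
Suppose that it is unstable. Choose a mixing flow on the measure space $[0,1]$ and let it act on all coordinates of $\mathcal B$ at once. This action of $\R$ is ergodic and commutes with the shift. By Lemma \ref{descent}, $(Z,\E(p\,|\,Z))$ is unstable. By (\ref{Lipschitz}), the same holds for some nilsystem factor $G/\Gamma$ of $Z$.

We may assume that $G$ is generated by its identity component and the translating element. Then the terms $G_j$, $j\ge2$, of the lower central series are closed and connected, and the groups $G_j\Gamma$ are closed (see Bergelson, Host and Kra \cite{BHK}, Section 4.1). If $G$ has step $s\ge2$, we apply Lemma \ref{descent} to the central subgroup $G_s$ and obtain a nilsystem of step $s-1$. When $G$ is abelian we apply it to the identity component. In this way we reach a finite factor $X_0$ such that $(X_0,p')$ is unstable, where $p'=\E(p\,|\,X_0)$.

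The factor $X_0$ is contained in some $\mathcal I_M$, so (\ref{periodic}) and convexity give $\E\|\sum_ip'_i\Pi_{U_i}\|\le\lambda$. But $\dim(W(0)\cap U_i)\le{\rm tr}(\Pi_{W(0)}\Pi_{U_i})$ and $\deg W\ge0$. Hence $\chi_{p'}(W)\le0$ for every curve $W$, a contradiction.
\end{proof}

\subsection{Progressions with difference prime to $n$}

Here $x$ is uniformly distributed in $\Z/n$ and $d$ in $(\Z/n)^*$. The estimates are uniform in $n$.

\begin{lemma}\label{two_point}
There are numbers $\kappa(N)\to0$ with the following property. Let $g:\Z/n\to[0,1]$, let $M\ge1$, and let $g_M(x)$ be the mean of $g$ over the class of $x$ modulo $\gcd(M,n)$. Then
\[
\E_{x,d}\Big|\frac1N\sum_{h=0}^{N-1}g(x+hMd)-g_M(x)\Big|\le\kappa(N)\,.
\]
\end{lemma}

\begin{proof}
By Parseval's identity, the mean square of the difference is
\[
\sum_{\xi\in\Z/n,\ M\xi\ne0}|\hat g(\xi)|^2\ \E_d\Big|\frac1N\sum_{h=0}^{N-1}e(hM\xi d/n)\Big|^2\,.
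\]
Modulo $1$, the number $M\xi d/n$ is uniformly distributed on the reduced fractions with some denominator $a\ge2$. None of these lies within $\beta$ of an integer if $a<1/\beta$. For larger $a$, inclusion--exclusion bounds the proportion that do by $2\beta+\tau(a)/\varphi(a)$, where $\tau$ is the divisor function. So this proportion tends to zero with $\beta$, uniformly in $a$. For the other fractions the inner average has modulus at most $1/(2N\beta)$. We take $\beta=N^{-1/2}$.
\end{proof}

For a real function $g$ on $\Z/n$, the {\em dual function} and the {\em Gowers norm} of order $s$ are defined by
\[
\mathcal D_sg(x)=\E_{y\in(\Z/n)^s}\prod_{\epsilon\in\{0,1\}^s,\ \epsilon\ne0}g(x+\epsilon\cdot y)\,,\qquad\|g\|_{U^s}^{2^s}=\E\,(g\,\mathcal D_sg)\,.
\]
We use two standard consequences of the Cauchy--Schwarz inequality (see Gowers \cite{Gowers} and Green and Tao \cite{GT}). First, $|\E(g'\mathcal D_sg)|\le\|g'\|_{U^s}$ if $|g|\le1$. Second, if $|b_i|\le1$ and $b_i$ does not depend on $y_i$, then
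\begin{equation}\label{box}
\Big|\E_yG(y)\prod_{i=1}^sb_i(y)\Big|^{2^s}\le\E_{y^{(0)},y^{(1)}}\prod_{\epsilon\in\{0,1\}^s}G\big(y_1^{(\epsilon_1)},\ldots,y_s^{(\epsilon_s)}\big)\,.
\end{equation}

\begin{lemma}\label{von_Neumann}
Let $h_1,\ldots,h_s$ be distinct integers, $s\ge2$. There is a constant $C$, depending only on them, such that for all $g_i:\Z/n\to[-1,1]$ and all $w\ge2$
\[
\Big|\E_{x,d}\prod_{i=1}^sg_i(x+h_id)\Big|\le C\big(w^{-1/2^s}+w\|g_s\|_{U^s}\big)\,.
\]
\end{lemma}

\begin{proof}
For a real function $a$ on $\Z/n$ put $\Lambda(a)=\E_{x,y\in\Z/n}\,a(y)\prod_ig_i(x+h_iy)$. We have to bound $\Lambda(v)$, where $v(y)=\prod_{p\mid n}\frac p{p-1}1_{p\nmid y}$. Let $v_w$ be the same product restricted to the primes $p\le w$, so that $0\le v_w\le w$.

Substitute $y=y_1+\cdots+y_s$ and $x=z-\sum_ih_iy_i$. Then $x+h_iy$ does not depend on $y_i$, and (\ref{box}) gives $|\Lambda(v-v_w)|\le\|v-v_w\|_{U^s}$. The forms $x+\epsilon\cdot(y_1,\ldots,y_s)$ are pairwise independent modulo every prime $p$. So for $S\subset\{0,1\}^s$ the probability that no form indexed by $S$ vanishes modulo $p$ is $(1-1/p)^{|S|}\beta_p(S)$, with $\beta_p(S)=1+O_s(p^{-2})$. By the Chinese remainder theorem,
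\[
\|v-v_w\|_{U^s}^{2^s}=\prod_{p\mid n,\ p\le w}\beta_p(\{0,1\}^s)\ \sum_S(-1)^{|S|}\prod_{p\mid n,\ p>w}\beta_p(S)=O_s(1/w)\,.
\]

In $\Lambda(v_w)$ substitute $y=\sum_{i<s}y_i$ and $x=y_s-\sum_{i<s}h_iy_i$. Now $v_w(y)$ does not depend on $y_s$, and we apply (\ref{box}) with $G=g_s(y_s+\sum_{i<s}(h_s-h_i)y_i)$. The right side of (\ref{box}) becomes the mean of the nonnegative quantity
\[
\Big(\E_z\prod_{\epsilon\in\{0,1\}^{s-1}}g_s(z+\epsilon\cdot u)\Big)^2
\]
over $u$ in a subgroup of $(\Z/n)^{s-1}$ of index at most $\prod_{i<s}|h_s-h_i|$. Its mean over the whole group is $\|g_s\|_{U^s}^{2^s}$. Hence $|\Lambda(v_w)|\le Cw\|g_s\|_{U^s}$.
\end{proof}

\section{Proof of Theorem \ref{gaps}}

In this section and the next we assume Theorem \ref{interpolation}, which is proved in Section \ref{Main_proof}. Put
\[
\eta=\varepsilon/4\,,\qquad m=\lceil6(\ell+1)^2/\eta^2\rceil\,,\qquad Q=Q(m,2^m,\eta)\,,
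\]
and let $a$ be the integer given by Lemma \ref{selection}. Since $N_t=0$ for $t>n$, we may suppose that $t\le n$.

\subsection{The case $n<Q$}

If $w^{(\gamma)}$ has degree less than $k$ on a set $S$ for $\ell+1$ values of $\gamma$, then so do all the words $w_j$. Each set $S$ therefore accounts for at most $\ell$ exceptional values, and $N_t\le\ell\,2^Q$.

\subsection{The case $n\ge Q$}

Let $g=(g_0,\ldots,g_\ell)$ be a tuple of polynomials of degree less than $k$. We say that a pair $(\gamma,f)$ {\em lies on} $g$ if $f=\sum_j\gamma^jg_j$. Any $\ell+1$ pairs with distinct $\gamma$ and with $\deg f<k$ lie on exactly one tuple. The next statement is a form of the curve decodability of Goyal and Guruswami \cite{GG}.

\begin{lemma}\label{curve}
Let $\gamma_1,\ldots,\gamma_a\in K$ be distinct. Let $f_1,\ldots,f_a$ have degree less than $k$, with ${\rm agr}(f_i,w^{(\gamma_i)})\ge k+\varepsilon n$. Then $m$ of the pairs $(\gamma_i,f_i)$ lie on a common tuple.
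\end{lemma}

\begin{proof}
Let $x\in\Z/n$ be random. Let $R$ be its class modulo $\gcd(Q,n)$, and let $C_i$ be the indicator of the event $f_i(\zeta^x)=w^{(\gamma_i)}(\zeta^x)$. After renumbering, we may suppose that Lemma \ref{selection} selects the indices $1,\ldots,m$. Put $A(x)=\{i\le m:C_i(x)=1\}$. The variable $\theta$ of that lemma satisfies $\E\,\theta\ge k/n+\varepsilon-\eta$.

Keeping the sets $A(x)$, let us first replace $\gamma_1,\ldots,\gamma_m$ by arbitrary distinct complex numbers, and $\zeta$ by any complex primitive $n$th root of unity. Consider the pattern $U(x)=U_{A(x)}$ defined by (\ref{UA}). The quantity $\lambda_Q(U)$ is a $1$-Lipschitz function of the law of $(R,A(x))$ in the $\ell^1$-norm. In the metric of Lemma \ref{random_subset} we therefore have
\[
\lambda_Q(U)\le\eta+\E(1-\theta+\eta)\le1-\frac kn-\eta\,.
\]
The pattern $\sigma U$ is obtained in the same way from the numbers $\sigma\gamma_i$, so it satisfies the same bound in its own metric. By Theorem \ref{interpolation}, $U$ has no nonzero solution of degree less than $k$.

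The condition $v\in U_A$ says that all minors of order $\ell+2$ vanish in the matrix with rows $(1,\gamma_i,\ldots,\gamma_i^\ell,v_i)$, $i\in A$. Thus the solutions of degree less than $k$ form the kernel of a matrix to which Lemma \ref{transfer} applies. If $c_1$ is large enough, there is no nonzero solution over $K$ for the original $\gamma_i$ and $\zeta$ either.

Now let $g$ be the tuple through the last $\ell+1$ of our $m$ pairs. The vector with coordinates $f_i-\sum_j\gamma_i^jg_j$, $i\le m$, is a solution of degree less than $k$. So it is zero.
\end{proof}

\subsection{Completion of the proof}

For each $t$-exceptional $\gamma$ choose a set $S_\gamma$ as in the definition, and a polynomial $f_\gamma$ of degree less than $k$ that agrees with $w^{(\gamma)}$ on it. Take a maximal collection of pairs $(\gamma,f_\gamma)$ of which no $\ell+2$ lie on a common tuple. By Lemma \ref{curve} it has fewer than $a$ members. Every other pair lies on a tuple determined by $\ell+1$ of them.

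Fix such a tuple $g$, and let $E$ be the set of points of $\mu_n$ at which $w_j\ne g_j$ for some $j$. Suppose that $(\gamma,f_\gamma)$ lies on $g$. Then $|S_\gamma\cap E|\ge t$, since otherwise we could take $S'=S_\gamma\setminus E$. At each point $z$ of this intersection,
\[
\sum_j\gamma^j\big(w_j(z)-g_j(z)\big)=0\,.
\]
For a given $z\in E$ this equation has at most $\ell$ roots $\gamma$. So at most $\ell n/t$ pairs lie on $g$, and
\[
N_t\le a+\binom a{\ell+1}\frac{\ell n}t\,.
\]
This proves (\ref{gap_bound}).

\section{Proofs of Theorem \ref{lists} and Corollary \ref{dimension}}

\begin{lemma}\label{rough}
Let $U$ be a pattern in $\C^r$, $r\le r_0$, taking at most $m$ values. Suppose that all prime factors of $n$ exceed $Q(r_0,m,\eta)$, and that
\begin{equation}\label{count}
\sum_x\dim\big(W/(W\cap U(x))\big)\ge k'\dim W
\end{equation}
for every subspace $W$. Then every nonzero solution has degree at least $k'-2\eta n$.
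\end{lemma}

\begin{proof}
We have $n>Q$ and $\gcd(Q,n)=1$. Condition (\ref{count}) also holds for each $\sigma U$. By Lemma \ref{metric} (ii), $\lambda_Q(\sigma U)\le1-k'/n+\eta$ in some metric, and Theorem \ref{interpolation} applies.
\end{proof}

\subsection{Lists of size $L$}

The choice of a minimal sublist below is taken from the work on random Reed--Solomon codes (see \cite{AGL}), and the partition by a flag from Chen and Zhang \cite{CZ}.

Put $\eta=\varepsilon/(2L)$ and $k'=k+2\eta n$, and take $c_2\ge Q(L,2^{L+1},\eta)$. Let $A(x)=\{i:f_i(\zeta^x)=w(\zeta^x)\}$. For $J\subset\{0,\ldots,L\}$ put
\[
{\rm wt}(J)=\sum_x\max\{|A(x)\cap J|-1,0\}\,.
\]
If the theorem fails, then ${\rm wt}(\{0,\ldots,L\})>k'L$. Choose a minimal $J$ with $|J|\ge2$ and ${\rm wt}(J)\ge k'(|J|-1)$, and fix $i_0\in J$. Let $V$ be the space of vectors $(v_i)_{i\in J}$ with $v_{i_0}=0$. Let $U(x)$ consist of those that are constant on $A(x)\cap J$. Over $K$, the vector $(f_i-f_{i_0})_{i\in J}$ is a nonzero solution of degree less than $k$. If $c_2$ is large enough, Lemma \ref{transfer} shows that there is such a solution over $\C$, for some primitive $n$th root of unity. By Lemma \ref{rough}, we obtain a contradiction once we have checked (\ref{count}).

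Let $W\subset V$ have dimension $s\ge1$, and let $l_i$ be the $i$th coordinate, regarded as a linear form on $W$. Choose a basis $l_{i_1},\ldots,l_{i_s}$ of $W^*$, and let $N_j$ be the span of its first $j$ members. Partition $J$ into the nonempty sets
\[
J_0=\{i:l_i=0\}\,,\qquad J_j=\{i:l_i\in N_j\setminus N_{j-1}\}\,,\quad j=1,\ldots,s\,.
\]
Suppose that $A(x)$ meets $b(x)$ of these sets, and take one form from each set that it meets. Subtracting the first of these forms from the others gives independent forms that vanish on $W\cap U(x)$. Hence the left side of (\ref{count}) is at least
\[
\sum_x\max\{b(x)-1,0\}={\rm wt}(J)-\sum_{j=0}^s{\rm wt}(J_j)\,.
\]
By minimality, ${\rm wt}(J_j)\le k'(|J_j|-1)$ for every $j$. So the last expression is at least $k's$, as required.

\subsection{The dimension of the space of solutions}

Let $W_0$ be a subspace at which $F$ is maximal. The inequalities $F(W)\le F(W_0)$ for $W\supset W_0$ say that the image of $U$ in $\C^r/W_0$ satisfies (\ref{count}) with $k'=k$. By Lemma \ref{rough}, a solution of this pattern of degree less than $k$ is determined by its coefficients in degrees at least $k-2\eta n$. These solutions thus form a space of dimension at most $2r\eta n$.

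Next, the solutions of $U$ of degree less than $k$ with values in $W_0$ form a space of dimension $F(W_0)+h'$. Here $h'$ is the dimension of the space of families
\[
l_x\in(W_0\cap U(x))^\bot\subset W_0^*\quad\mbox{with}\quad\sum_xl_x\zeta^{xj}=0\,,\quad0\le j<k\,.
\]
By Fourier inversion, such a family has the form $l_x=\zeta^xg(\zeta^x)$, where $g$ is a solution of degree less than $n-k$ of the pattern $(W_0\cap U(x))^\bot$. For $W\subset W_0$, the left side of (\ref{count}) for this pattern and the subspace $W^\bot$ equals
\[
(n-k)\dim W^\bot+F(W_0)-F(W)\,.
\]
So Lemma \ref{rough} applies with $k'=n-k$, and $h'\le2r\eta n$. Adding the two estimates proves Corollary \ref{dimension}.

\section{Proof of Theorem \ref{interpolation}}\label{Main_proof}

Suppose that the theorem fails for some $r_0,m,\eta$. For each $j$ choose a counterexample with $Q=j!$. It consists of an integer $n\ge j!$, a colouring $c:\Z/n\to\{1,\ldots,m\}$, subspaces $U_1,\ldots,U_m$ with $U(x)=U_{c(x)}$, a number $\lambda_j$, and a nonzero solution $f$ with $\deg f<(1-\lambda_j-\eta)n$. We usually omit the index $j$. After applying an automorphism of $\C$, we may assume that $\zeta=e(1/n)$.

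Limits in $j$ will be taken along a fixed nonprincipal ultrafilter. We may assume that $r$ is constant, and we put $\lambda=\lim\lambda_j\in[0,1-\eta]$.

\subsection{A random conjugate}

For $d\in(\Z/n)^*$ choose an automorphism $\sigma_d$ of $\C$ with $\sigma_d(\zeta^d)=\zeta$. Choose also a linear map $A_d$ that carries the metric attached to $\sigma_d$ to the standard metric. Put $f_d=A_df^{\sigma_d}$ and $U_i^d=A_d\sigma_dU_i$. Applying $\sigma_d$ to the relation $f(\zeta^{hd})\in U_{c(hd)}$, we get
\[
f_d(\zeta^h)\in U^d_{c(hd)}\quad\mbox{for all }h\,.
\]
Let $E_d$ be the span of the vectors $X^af_d$ with $0\le a\le\eta n/2$. Its elements have degree less than $(1-\lambda_j-\eta/2)n$. We give it the Hermitian norm $(\sum_{h\in\Z/n}|g(\zeta^h)|^2)^{1/2}$.

Choose $x\in\Z/n$ and $d\in(\Z/n)^*$ uniformly, and then a standard complex Gaussian vector $g\in E_d$. For $h\in\Z$ put
\[
\omega_h=c(x+hd)\,,\qquad u_h=g\big(\zeta^{xd^{-1}+h}\big)\in U^d_{\omega_h}\,.
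\]
Replacing $x$ by $x+d$ shifts both sequences. So the joint law of $(U_i^d)$, $(\omega_h)$ and $(u_h)$ is invariant under the shift. Given $x$ and $d$, the vector $u_0$ is Gaussian with covariance at most $\Id$. Therefore
\begin{equation}\label{moments}
\E|u_0|^4\le2r^2\,,\qquad\E|u_0|^2=\frac{\dim E_d}n\ge\frac\eta2\,.
\end{equation}
These laws are tight, so they have a weak limit. The limit defines a system $Y_1$, not necessarily ergodic, whose coordinates we denote by $U_i$, $\omega_h$, $u_h$. The subspaces $U_i$ are invariant functions, and $u_h\in U_{\omega_h}$ almost surely. By (\ref{moments}), $u_0\ne0$ with positive probability.

\begin{lemma}\label{entire}
Almost surely on $Y_1$ there is an entire function $u:\C\to\C^r$ with $u(h)=u_h$ for $h\in\Z$, such that the mean of $\log|u|$ over $|z|=R$ is at most $2(1-\lambda-\eta/6)R+O(\log R)$. It can be chosen measurably, so that the shift replaces $u(z)$ by $u(z+1)$.
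\end{lemma}

\begin{proof}
Put $\tau=1-\lambda-\eta/3$, $\alpha=-\eta/12$ and $\beta=\tau+\eta/12$. Then $\beta-\alpha=1-\lambda-\eta/6<1$. Take a smooth function $\psi$ supported in $[\alpha,\beta]$ and equal to $1$ on $[0,\tau]$. Define
\[
\phi(z)=\int\psi(\theta)e(\theta z)\,d\theta\,,\qquad u(z)=\sum_hu_h\phi(z-h)\,.
\]
Almost surely $u_h=O(1+|h|)$, by (\ref{moments}) and the Borel--Cantelli lemma. Integrating by parts in $\phi$, we see that $u$ is entire and that
\[
\log|u(z)|\le2\pi\max\{-\alpha\,{\rm Im}\,z,\,-\beta\,{\rm Im}\,z\}+O(\log(2+|z|))\,.
\]
The first term on the right has mean $2(\beta-\alpha)R$ over the circle.

For $\theta\in[0,\tau]$, Poisson summation gives $\sum_he(\theta h)\phi(-h)=1$. Before we pass to the limit, and once $\lambda_j$ is close to $\lambda$, the sequence $(u_h)$ is a combination of such exponentials. So $u_0=\sum_hu_h\phi(-h)$. By (\ref{moments}) the tails of this series are uniformly small in $L^1$, and the identity persists in the limit. By stationarity, $u(h)=u_h$ for all $h$.
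\end{proof}

\begin{lemma}\label{classes}
For every $M\ge1$, almost surely on $Y_1$,
\[
\lim_{N\to\infty}R_N\le\lambda\,,\quad\mbox{where}\quad R_N=\frac1M\sum_{a=0}^{M-1}\Big\|\frac1N\sum_{h=0}^{N-1}\Pi_{U_{\omega_{a+hM}}}\Big\|\,.
\]
\end{lemma}

\begin{proof}
Consider $R_N$ for the $j$th counterexample, with $j\ge M$. Replace each inner average by the mean of $\Pi_{U^d_{c(y)}}$ over the $y$ congruent to $x+ad$ modulo $\gcd(M,n)$. By Lemma \ref{two_point}, this changes $R_N$ by at most $m\kappa(N)$ in $L^1$. Since $d$ is a unit, $x+ad$ runs evenly through these classes. Since $M$ divides $Q$, the triangle inequality shows that the new expression is at most $\lambda_Q(\sigma_dU)\le\lambda_j$.

The function $R_N$ is bounded and continuous. Hence on $Y_1$ we have $\E\max\{R_N-\lambda,0\}\le m\kappa(N)$. By the ergodic theorem $R_N$ converges almost surely, and the lemma follows.
\end{proof}

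\subsection{The structure of the colouring}

We recall the facts that we need about the seminorms of Host and Kra \cite{HK}. For a bounded real function $H$ on a system, not necessarily ergodic, they are given by
\begin{equation}\label{seminorm}
\hk H_s^{2^s}=\lim_{N_s\to\infty}\cdots\lim_{N_1\to\infty}\E_a\int\prod_{\epsilon\in\{0,1\}^s}H\circ T^{a_1^{(\epsilon_1)}+\cdots+a_s^{(\epsilon_s)}}\,,
\end{equation}
where $a_i^{(0)},a_i^{(1)}$ run over $\{1,\ldots,N_i\}$. There is an increasing sequence of factors $\mathcal Z_s$ with the following properties.
\begin{itemize}
\item[(a)] A bounded function is $\mathcal Z_{s-1}$-measurable if and only if it is orthogonal to every bounded $H$ with $\hk H_s=0$ (Chu, Frantzikinakis and Host \cite{CFH}, Section 2.2).
\item[(b)] Such a function is also $\mathcal Z_{s-1}$-measurable on almost every ergodic component (\cite{CFH}, Corollary 3.3).
\item[(c)] For an ergodic system, $\mathcal Z_s$ is an inverse limit of nilsystems (\cite{HK}, Theorem 10.1).
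\end{itemize}
The next lemma is an analogue, for differences prime to $n$, of the description of strongly stationary processes by Frantzikinakis \cite{Fra}.

\begin{lemma}\label{structure}
There is a system $Z$, almost all of whose ergodic components are of nil type, and a weight $q$ on $Z$, such that
\begin{equation}\label{sampling}
\Prob(\omega_{h_1}=i_1,\ldots,\omega_{h_s}=i_s)=\int_Z\prod_{l=1}^sq_{i_l}\circ T^{h_l}
\end{equation}
for all distinct $h_1,\ldots,h_s$ and all $i_1,\ldots,i_s$.
\end{lemma}

\begin{proof}
Let $G$ and $\Omega$ be the ultraproducts of the sets $\Z/n$ and $\Z/n\times(\Z/n)^*$, with their Loeb measures \cite{Loeb}. Every bounded measurable function on these spaces is almost everywhere the ultralimit of functions with the same bound, and its integral is the limit of their means. The map $T(x,d)=(x+d,d)$ preserves the measure on $\Omega$, and the sequence $c\circ T^h$ has the law of $(\omega_h)$.

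Call a function on $G$ {\em dual} if it is an ultralimit of functions $\mathcal D_sg$, with $s$ fixed and $|g|\le1$. Let $\mathcal N$ be the $\sigma$-algebra generated by all dual functions, and put $q_i=\E(1_{c=i}\,|\,\mathcal N)$. Represent $1_{c=i}-q_i$ by a sequence of functions $g$ with $|g|\le1$. Since it is orthogonal to every dual function, we have $\lim\|g\|_{U^s}=0$ for all $s$. By Lemma \ref{von_Neumann}, we may replace the indicators $1_{c=i}$ by the functions $q_i$, one at a time, in the probability on the left of (\ref{sampling}). This proves (\ref{sampling}) with $\Omega$ in place of $Z$.

The functions $q_i$ are measurable with respect to countably many dual functions. Let $Z$ be the factor of $\Omega$ generated by these functions and their translates. It can be realised on a standard Borel space. By (a)--(c), it remains to show that a dual function $D$ of order $s$ is orthogonal to every bounded function $H$ on $Z$ with $\hk H_s=0$.

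Represent $H$ by functions $H(x,d)$ on the finite sets. Then
\begin{equation}\label{dual}
\Big|\int HD\Big|\le\lim\E_d\|H(\cdot,d)\|_{U^s}\,.
\end{equation}
For probability measures $\pi_1,\ldots,\pi_s$ on $\Z/n$, consider
\begin{equation}\label{cube}
\E_x\E_y\prod_{\epsilon\in\{0,1\}^s}H\big(x+y_1^{(\epsilon_1)}+\cdots+y_s^{(\epsilon_s)},d\big)\,,
\end{equation}
where the $y_i^{(0)},y_i^{(1)}$ are independent with law $\pi_i$. As a function of any one $\pi_i$, this is an average of expressions $\sum_\xi|\hat g(\xi)|^2|\hat\pi_i(\xi)|^2$. It therefore does not increase when $\pi_i$ is replaced by the uniform measure. It follows that (\ref{cube}) is at least $\|H(\cdot,d)\|_{U^s}^{2^s}$.

Now let $\pi_i$ be the law of $ad$, with $a$ uniform in $\{1,\ldots,N_i\}$. Average over $d$, pass to the limit in $j$, and let the $N_i$ tend to infinity as in (\ref{seminorm}). We find that the right side of (\ref{dual}) is at most $\hk H_s=0$.
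\end{proof}

\subsection{Completion of the proof}

Let $Y_2=Z\times\mathcal B$. Use the $h$th coordinate of $\mathcal B$ to select a colour $\omega_h$ with distribution $q\circ T^h$. By Lemma \ref{structure}, the resulting sequence has the same law as $(\omega_h)$ on $Y_1$. We can therefore form the relatively independent joining of $Y_1$ and $Y_2$ over this common factor.

Choose an ergodic component $Y$ of the joining on which $u$ is not identically zero and the conclusions of Lemmas \ref{entire} and \ref{classes} hold almost surely, as do the relations $u_h\in U_{\omega_h}$. Since $\mathcal B$ is weakly mixing, the ergodic components of $Y_2$ have the form $Z'\times\mathcal B$, where $Z'$ is a component of $Z$. So we may also require that $Y$ be an extension of $Z'\times\mathcal B$ with $Z'$ of nil type.

On $Y$ the subspaces $U_i$ are constant, and we use the notation of Section \ref{Curves}. Let $p$ be the weight $p_i=1_{\omega_0=i}$ on $Z'\times\mathcal B$. By Lemma \ref{classes} and the ergodic theorem, $p$ satisfies (\ref{periodic}).

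Let $W(z)$ be the line spanned by $u(z)$, extended holomorphically across the zeros of $u$. Let $\nu_0$ be the divisor of these zeros. Then $\frac1{2\pi}\Delta\log|u|=\nu_W+\nu_0$, and Lemmas \ref{Jensen} and \ref{entire} give
\[
\deg W+\overline{\nu_0}\le1-\lambda-\frac\eta6\,.
\]
We have $W(0)\subset U_{\omega_0}$ unless $u_0=0$, and $\Prob(u_0=0)\le\overline{\nu_0}$. Consequently,
\[
\chi_p(W)\ge1-\overline{\nu_0}-\deg W-\lambda\ge\frac\eta6\,.
\]
This contradicts Corollary \ref{stable}, and Theorem \ref{interpolation} is proved.

\section{Examples}\label{Examples}

\subsection{The order $n/t$}

Let $s=\lceil k+\varepsilon n\rceil\le n$ and $t\le\varepsilon n$. Choose a set $S_0\subset\mu_n$ of size $s$, and $\lfloor(n-s)/t\rfloor$ disjoint sets $B_i$ of size $t$ outside it. Choose distinct $\gamma_i\in K$. Put $w_0=-\gamma_i$ and $w_1=1$ on $B_i$, and $w_0=w_1=0$ elsewhere. Then $w_0+\gamma_iw_1$ vanishes on $S_0\cup B_i$. If fewer than $t$ points are removed from this set, $w_1$ still has at least $k$ zeros and one nonzero value on what remains. Hence every $\gamma_i$ is $t$-exceptional, and $N_t\ge\lfloor(n-s)/t\rfloor$.

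\subsection{Small divisors of $n$}

Let $n=aN$ with $a\ge3$. Put $k=(a-2)N+1$, $L=a-1$ and $w(z)=z^{(a-1)N}$. The $a$ polynomials
\[
f_\omega=X^{(a-1)N}-\frac{X^n-1}{X^N-\omega}\,,\qquad\omega\in\mu_a\,,
\]
are distinct and have degree less than $k$. Each agrees with $w$ at $(a-1)N$ points. Thus
\[
\sum_\omega{\rm agr}(f_\omega,w)=n+Lk+\frac{a-2}a\,n-(a-1)\,,
\]
and the hypothesis on the prime factors of $n$ cannot be omitted from Theorem \ref{lists}.

\end{document}
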